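# Sector estimates for Fuchsian groups beyond the Lax–Phillips exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated Fuchsian group with critical exponent $\delta>1/2$. We prove the Bourgain–Kontorovich–Sarnak sector estimate for the harmonics $(n,k)$ with error
$$T^{1+\frac{(2\delta-1)^2}{2\delta+1}+\varepsilon}+T^{1+\varepsilon}\big((1+|n|)(1+|k|)\big)^{\delta-1/2}.$$
Cusps are allowed, and both angles may be restricted to arbitrary intervals. For every $\delta<1$ this improves on the Lax–Phillips remainder, even for $n=k=0$.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb R)$ act on the unit disc $\mathbb D$, with origin $o$, boundary $\mathbb T$ and Poisson kernel $P(x,b)=(1-|x|^2)/|x-b|^2$. For $g\in G$ put
$$t(g)=d(o,go),\qquad b(g)=go/|go|,$$
with $b(g)=1$ if $go=o$. Then $\|g\|^2=2\cosh t(g)$. If $g=k_{\theta_1}a_tk_{\theta_2}$ is the Cartan decomposition, then $b(g)=e^{2i\theta_1}$ and $b(g^{-1})=e^{-2i\theta_2}$, up to signs fixed by convention.

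Throughout, $\Gamma<G$ is discrete and finitely generated, with limit set $\Lambda$ and critical exponent $\delta\in(1/2,1]$. We put $\alpha=\delta-\frac12$.

By [Pa, LP, Su], the spectrum of the Laplacian $\Delta\ge0$ on $\Gamma\backslash\mathbb D$ below $1/4$ consists of finitely many eigenvalues $s_j(1-s_j)$, where $\delta=s_0>\dots>s_J>1/2$. The lowest is simple, with eigenfunction $\varphi_0=\int P(\cdot,b)^\delta d\mu(b)$. Here $\mu$ is the Patterson–Sullivan measure. It has no atoms, and we normalise it by $\|\varphi_0\|_2=1$.

### Previous results

For $\delta<1$, Bourgain, Kontorovich and Sarnak [BKS] proved
$$\sum_{\|\gamma\|<T}e^{2in\theta_1(\gamma)+2ik\theta_2(\gamma)}=\sum_jc_j(n,k)T^{2s_j}+O\big(T^{\frac14+\frac{3\delta}2}(\log T)^{\frac14}(1+|n|+|k|)^{\frac34}\big).\tag{1.1}$$
For $n=k=0$, Lax and Phillips [LP] had obtained the error $T^{(2+2\delta)/3}$, up to logarithms. This is proposed in [BKS] as the natural remainder for (1.1). To my knowledge it is still the best explicit exponent in infinite covolume, even for $n=k=0$.

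Later work treats higher dimensions and other counting problems: Vinogradov [Vi], Mohammadi–Oh [MO], Edwards–Oh [EO] and Kontorovich–Lutsko [KL]. It does not pass the Lax–Phillips exponent.

For lattices, Good [Go] obtained Selberg's error $O_{n,k}(T^{4/3})$ for fixed harmonics. Sharp sectors were treated with larger exponents in [Bo, RT, GN]. Chatzakos and Dimakis [CD] recently proved square-root cancellation for cocompact groups and almost every pair of base points. Their method does not apply when the two base points coincide, as they do here.

### New results

Fix constants $B_0,B_1,\dots$. A *weight of frequency $N\ge1$* is a function $v:\mathbb T\to\mathbb C$ with $|v|\le B_0$ that is smooth outside a set $E$ of at most $B_0$ points and satisfies $|v^{(j)}|\le B_jN^j$ outside $E$. Implied constants depend only on $\Gamma$, $\varepsilon$ and the $B_j$.

**Theorem 1.** *Let $v_1,v_2$ be weights of frequencies $N_1,N_2$, and put $Q=N_1N_2$. There are constants $c_j=c_j(v_1,v_2)\ll Q^{\delta-s_j+\varepsilon}$ such that, for all $T\ge2$,*
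$$\sum_{\gamma\in\Gamma,\ \|\gamma\|<T}v_1(b(\gamma))\,v_2(b(\gamma^{-1}))=\sum_{j=0}^Jc_jT^{2s_j}+O\Big(T^{1+\frac{(2\delta-1)^2}{2\delta+1}+\varepsilon}+T^{1+\varepsilon}Q^{\delta-\frac12}\Big).$$
*Moreover $c_0=\sqrt\pi\,\dfrac{\Gamma(\delta-1/2)}{\Gamma(\delta+1)}\,\mu(v_1)\mu(v_2)$.*

The sum (1.1) is a special case, with $Q=(1+|n|)(1+|k|)$. So is the same sum with $\theta_1,\theta_2$ restricted to intervals, and the estimate is uniform in the intervals. With $u=2\delta-1$, the results compare as follows.

| | exponent of $T$ | at $\delta=3/4$ | harmonics with a power saving |
|---|---|---|---|
| [BKS] | $1+3u/4$ | $1.375$ | $N_1+N_2\le T^{u/3-\varepsilon}$ |
| [LP] | $1+u/3$ | $1.166\ldots$ | $n=k=0$ |
| Theorem 1 | $1+u^2/(2+u)$ | $1.1$ | $N_1N_2\le T^{2-\varepsilon}$ |

The new exponent is strictly the smallest for all $1/2<\delta<1$. For lattices it gives $T^{4/3+\varepsilon}$ for all sharp bisectors. (The bound $|c_j(n,k)|\ll|c_j(0,0)|$ stated in [BKS] is neither used nor asserted here.)

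Theorem 1 follows from a bound for the Poincaré series
$$Z(s;v_1,v_2)=\sum_{\gamma\in\Gamma}v_1(b(\gamma))\,v_2(b(\gamma^{-1}))\,e^{-st(\gamma)}.$$
We write $s=\sigma+i\tau$ and $\nu=\max(\delta-\sigma,0)$, and we set
$$\Omega_\varepsilon=\{s:\ \tfrac12+\varepsilon\le\sigma\le2,\ |s-s_j|\ge\varepsilon\text{ for all }j\}.$$

**Theorem 2.** *The series $Z(s;v_1,v_2)$ continues meromorphically to $\sigma>1/2$, with at most simple poles at the $s_j$ and no other poles. On $\Omega_\varepsilon$,*
$$Z(s;v_1,v_2)\ll(|s|+Q)^{\nu+\varepsilon}.$$

One can go further when $\Gamma$ is torsion-free and convex cocompact with $\delta<1$. Let $R(s)=(\Delta-s(1-s))^{-1}$. By Bourgain–Dyatlov [BD, Theorem 2] there is $\beta\in(0,1/4)$ with the following property. For $\phi\in C_c^\infty(\Gamma\backslash\mathbb D)$, the operator $\phi R(s)\phi$ continues holomorphically to $\frac12-\beta\le\sigma\le\frac32$, $|\tau|\ge C_0(\varepsilon)$, and there
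$$\|\phi R(s)\phi\|\ll_\phi|\tau|^{-1+2\beta+\varepsilon}.\tag{1.2}$$

**Theorem 3.** *For such $\Gamma$ and fixed smooth $v_1,v_2$, the error in Theorem 1 is*
$$O\big(T^{1+\varepsilon}+T^{2\delta-\frac{2(\alpha+\beta)}{1+\alpha+2\beta}+\varepsilon}\big).$$

This is a strict improvement, since the exponent in Theorem 1 equals $2\delta-\frac{2\alpha}{1+\alpha}$.

### Method

The classical argument pairs the resolvent with two point masses. At frequency $\lambda$, however, only directions within about $1/\lambda$ of $\Lambda$ meet distant orbit points. These directions have measure about $\lambda^{\delta-1}$. We replace each point mass by a source that radiates only in these directions, and so has smaller $L^2$ norm (§§4–5). A stopping-time decomposition then handles high harmonics, jumps and cusps together (§6).

Localising near $\Lambda$ at the scale of the wavelength is an idea from work on fractal Weyl bounds and the fractal uncertainty principle [GLZ, DZa]. Our sources are a local form of Helgason's inversion formula [He]. The stopping time uses Sullivan's shadows and resembles the partitions in [DZw].

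## 2. Preliminaries

We take $\varepsilon$ small. In exponents, $O(\varepsilon)$ denotes an absolute multiple of $\varepsilon$. We write $r(x)=d(o,x)$, $dx$ for hyperbolic area, and $db$ for normalised arc length. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

**Counting.** By [LP], $\#\{\gamma:t(\gamma)\le r\}\ll e^{\delta r}$. Hence, for $\frac14\le\sigma\le2$ and $\lambda\ge1$,
$$\sum_\gamma e^{-\sigma t(\gamma)}\min(1,\lambda e^{-t(\gamma)})\ll\lambda^{\nu+\varepsilon}.\tag{2.1}$$

**The limit set.** The box dimension of $\Lambda$ is $\delta$ [SU]. So its $h$-neighbourhood has measure $\ll h^{1-\delta-\varepsilon}$. Also
$$\operatorname{dist}(b(\gamma),\Lambda)\ll e^{-t(\gamma)}.\tag{2.2}$$
To see this, fix two distinct limit points. One of them, $\xi$, is at distance $\gg1$ from $\gamma^{-1}o$, and then $|\gamma\xi-\gamma o|^2=|\gamma'(\xi)||\gamma'(o)|\ll e^{-2t(\gamma)}$.

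**Hyperbolic geometry.** We use two standard facts freely. Two rays from $o$ with endpoints $b,b'$ are $O(1)$ apart at time $u$ if and only if $|b-b'|\ll e^{-u}$. If $d(p,z)+d(z,q)\le d(p,q)+O(1)$, then $z$ is within $O(1)$ of the segment $[p,q]$. We also use the cocycle identity
$$P(gx,gb)=P(x,b)P(go,gb).\tag{2.3}$$

For $g\in G$ write $t=t(g)$, $P_1=P(x,b(g))$, $P_2=P(y,b(g^{-1}))$ and $\ell=r(x)+r(y)$. Define $\Theta=\Theta_g(x,y)$ by
$$d(x,gy)=t-\log(P_1P_2)+\Theta.$$

**Lemma 2.1.** *Suppose $t>0$.*

(a) *$2\cosh d(x,gy)=e^t/(P_1P_2)+O(e^\ell)$.*

(b) *If $\ell\le t-2$, then $\Theta\ll e^{\ell-t}$.*

(c) *For $x,y$ in a fixed compact set and $t$ large, $\Theta$ and each of its derivatives are $O(e^{-t})$.*

*Proof.* After rotating $x$ and $y$, we may assume $g$ is the translation with $b(g)=1$ and $b(g^{-1})=-1$. In the hyperboloid model put $x_\pm=x_0\pm x_1$. Then
$$P(x,\pm1)=1/x_\mp,\qquad e^{-r(x)}\le x_\pm\le e^{r(x)},\qquad x_2^2\le x_+x_-.$$
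With $d=d(x,gy)$ we have
$$2\cosh d=e^tx_-y_+-2x_2y_2+e^{-t}x_+y_-,$$
which gives (a). It follows that
$$e^\Theta(1+e^{-2d})=1-2e^{-t}\frac{x_2y_2}{x_-y_+}+e^{-2t}\frac{x_+y_-}{x_-y_+}.$$
The two fractions are at most $e^\ell$ and $e^{2\ell}$ in absolute value, and $d\ge t-\ell$. This gives (b). For (c), note also that $e^{-d}$ is a smooth function of $1/\cosh d$ that vanishes at $0$. ∎

**Operators.** For a radial kernel $k$, let $\mathcal K[k]$ be the operator on $L^2(\Gamma\backslash\mathbb D)$ with kernel $\sum_\gamma k(d(x,\gamma y))$. Schur's test gives $\|\mathcal K[k]\|\le\|k\|_{L^1(\mathbb D)}$.

Put $F^\Gamma=\sum_\gamma F\circ\gamma$, and let $(\cdot,\cdot)$ be the bilinear pairing on $L^2(\Gamma\backslash\mathbb D)$. Unfolding gives
$$(\mathcal K[k]F_2^\Gamma,F_1^\Gamma)=\sum_\gamma\iint F_1(x)F_2(y)\,k(d(x,\gamma y))\,dx\,dy.\tag{2.4}$$

If $F$ is supported in a fixed ball, then $\|F^\Gamma\|_2\ll\|F\|_2$. If $|F|\le e^{-5r/2}$, then $\|F^\Gamma\|_2\ll1$, because $|F(x)F(\gamma x)|\le e^{-5t(\gamma)/4}e^{-5r(x)/4}$.

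The resolvent kernel of $\mathbb D$ is a Legendre function of the second kind (see [Bor, Chapter 4]), namely
$$G_s(r)=\mathfrak c(s)e^{-sr}\sum_{j\ge0}\frac{(\frac12)_j(s)_j}{j!\,(s+\frac12)_j}e^{-2jr},\qquad\mathfrak c(s)=\frac{\Gamma(s)}{2\sqrt\pi\,\Gamma(s+\frac12)}.$$
We have $R(s)=\mathcal K[G_s]$ for $\sigma>1$. For $\sigma>0$ we have $|(s)_j|\le|(s+\frac12)_j|$, so
$$|G_s(r)/\mathfrak c(s)-e^{-sr}|\le e^{-\sigma r}e_0(r),\qquad e_0(r)=(1-e^{-2r})^{-1/2}-1\in L^1(\mathbb D).\tag{2.5}$$
Therefore
$$\mathcal K[e^{-sr}]=R(s)/\mathfrak c(s)+\mathcal E(s),\tag{2.6}$$
where $\mathcal E(s)$ is holomorphic and uniformly bounded on $\sigma>0$. This continues the left side meromorphically to $\sigma>1/2$. Since $|\operatorname{Im}(s(1-s))|=(2\sigma-1)|\tau|$, the spectral theorem and Stirling's formula give
$$\|R(s)/\mathfrak c(s)\|\ll|s|^{-1/2}\quad\text{on }\Omega_\varepsilon.\tag{2.7}$$

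Finally, put $\widehat F(s,b)=\int F(x)P(x,b)^s\,dx$.

## 3. Continuation with a crude bound

**Lemma 3.1.** *As a bounded bilinear form on $C^2(\mathbb T)$, $Z(s;\cdot,\cdot)$ continues meromorphically to $\sigma>1/2$, with at most simple poles at the $s_j$ and no others. On $\Omega_\varepsilon$,*
$$Z(s;v_1,v_2)\ll|s|^3\|v_1\|_{C^2}\|v_2\|_{C^2}.$$
*The residue at $\delta$ is $\sqrt\pi\,\Gamma(\delta-\frac12)\Gamma(\delta)^{-1}\mu(v_1)\mu(v_2)$.*

*Proof.* Assume $\|v_i\|_{C^2}\le1$ and $1/2<\sigma\le2$. In polar coordinates $(r,b)$ put
$$u_i=\chi(r-1)e^{-sr}v_i(b),\qquad F_i=\mathfrak c(s)(\Delta-s(1-s))u_i.$$
For $r\ge2$ we have $F_i=\mathfrak c(s)e^{-sr}\big(s(\coth r-1)v_i-v_i''/\sinh^2r\big)$. Including the terms from the cutoff, we get $|F_i|\ll|s|e^{-(\sigma+2)r}$ everywhere. Thus $\|F_i^\Gamma\|_2\ll|s|$.

Since $u_i$ and $\Delta u_i$ lie in $L^2(\mathbb D)$,
$$u_i(x)=\mathfrak c(s)^{-1}\int G_s(d(x,y))F_i(y)\,dy.$$
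Multiply by $e^{sr(x)}$ and let $x\to b$ radially. By (2.5), replacing $G_s/\mathfrak c(s)$ by $e^{-sd}$ costs $\ll|s|\int e^{-2r(y)}e_0(d(x,y))\,dy$, which tends to $0$. Also $e^{r(x)-d(x,y)}$ tends to $P(y,b)$ and is at most $e^{r(y)}$. Dominated convergence gives
$$\widehat F_i(s,b)=v_i(b).$$

In the notation of Lemma 2.1, both $e^{t-d(x,\gamma y)}$ and $P_1P_2$ are at most $e^\ell$. Using Lemma 2.1(b) when $\ell\le t-2$, and the trivial bound otherwise, we get
$$|e^{-sd(x,\gamma y)}-e^{-st}(P_1P_2)^s|\ll|s|e^{(\sigma+1/2)(\ell-t)}.$$
Integrate against $F_1(x)F_2(y)$, noting that $e^{-3r/2}\in L^1(\mathbb D)$, and sum over $\gamma$. By (2.4), for $\sigma>1$,
$$Z(s;v_1,v_2)=(\mathcal K[e^{-sr}]F_2^\Gamma,F_1^\Gamma)+\sum_\gamma O\big(|s|^3e^{-(\sigma+1/2)t(\gamma)}\big).$$
The last series has holomorphic terms and converges locally uniformly on $\sigma>1/2$. The continuation and the bound now follow from (2.6) and (2.7).

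At $s=\delta$, the residue of $R(s)$ is $\varphi_0\otimes\varphi_0/(2\delta-1)$, and $\int F_i\varphi_0=\mu(v_i)$ by Fubini. So the residue of $Z$ is $\mu(v_1)\mu(v_2)/((2\delta-1)\mathfrak c(\delta))$, as stated. ∎

## 4. Sources with a prescribed radiation pattern

Let $\lambda\ge2$ with $\lambda\asymp2+|\tau|$. Call $v\in C^\infty(\mathbb T)$ *slow* if $v^{(j)}\ll_j\lambda^{(1-\varepsilon)j}$ for all $j\ge0$. Call $v$ a *chirp* if $v=v_0e^{i\tau f}$, where $v_0$ is slow and $f$ is real with $f^{(j)}\ll_j1$. Estimates below may depend on these implied constants.

**Lemma 4.1.** *Let $0\le\sigma\le2$, let $|\tau|$ be large, and let $v$ be a chirp. There is a smooth $F$, supported in a fixed ball $\mathbb B\subset\mathbb D$, such that:*

(i) *$\|\widehat F(s,\cdot)-v\|_{C^2}\ll\lambda^{-10}$;*

(ii) *$\|F\|_2\ll\lambda^{1/2+\varepsilon}\|v\|_2$;*

(iii) *$\int A(x)F(x)P(x,b)^s\,dx\ll\lambda^\varepsilon\|A\|_{C^2(\mathbb B)}$ for all $A$ and all $b\in\mathbb T$.*

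*If $v$ is slow and independent of $s$, then $F$ can be taken holomorphic in $s$.*

*Proof.* **The slow case.** Fix a nonzero smooth radial $\Psi\ge0$ supported in $1\le r\le2$. The function $\log(P(x,b')/P(x,b))$ has Euclidean gradient of length
$$\frac{2|b-b'|}{|x-b||x-b'|}\gg|b-b'|.$$
On the support of $\Psi$, all its derivatives are $O(|b-b'|)$. So for bounded real $p,p'$, integration by parts gives
$$\int A\,\Psi\,P(x,b)^{p-i\tau}P(x,b')^{p'+i\tau}dx\ll_j\|A\|_{C^j}(1+\lambda|b-b'|)^{-j}.\tag{4.1}$$

Let $\Phi_s=\int P(\cdot,b)^sdb=\Phi_{1-s}$ be the spherical function. Stationary phase at the two critical points gives, for $1\le r\le2$,
$$\Phi_s(r)=\frac{e^{(s-1/2)r\mp i\pi/4}+e^{-(s-1/2)r\pm i\pi/4}}{\sqrt{2\pi|\tau|\sinh r}}+O(\lambda^{-3/2}),\qquad\pm=\operatorname{sgn}\tau.$$
Square this and integrate the oscillating terms by parts. We obtain
$$m:=\int\Psi\,\Phi_s^2\,dx=\frac2{|\tau|}\int\Psi(r)\,dr+O(\lambda^{-2}),$$
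so $|m|\asymp1/\lambda$. For $w\in C^\infty(\mathbb T)$ define
$$F_w(x)=m^{-1}\Psi(x)\int w(b)P(x,b)^{1-s}db,\qquad\mathcal Tw=\widehat{F_w}(s,\cdot).$$

The operator $\mathcal T$ is a convolution on $\mathbb T$, and $\mathcal T1=1$ by the choice of $m$. By (4.1) its kernel is $\ll\lambda(1+\lambda|b-b'|)^{-3}$. Hence $\mathcal T$ is uniformly bounded on $L^2$ and $L^\infty$, it commutes with differentiation, and
$$\|(1-\mathcal T)w\|_\infty\ll\lambda^{-1}\|w'\|_\infty.$$

Take $M=\lceil12/\varepsilon\rceil$, $w=\sum_{j<M}(1-\mathcal T)^jv$ and $F=F_w$. Then $v-\mathcal Tw=(1-\mathcal T)^Mv$. Its $C^2$ norm is $\ll\lambda^{-M}\lambda^{(1-\varepsilon)(M+2)}\le\lambda^{-10}$, which is (i).

Expanding $\|F\|_2^2$ and using (4.1) and Schur's test gives $\|F\|_2^2\ll\lambda^2\lambda^{-1}\|w\|_2^2\ll\lambda\|v\|_2^2$. By (4.1) with $j=2$, the integral in (iii) is $\ll\|w\|_\infty\|A\|_{C^2}\ll\|A\|_{C^2}$. So (ii) and (iii) hold without the factor $\lambda^\varepsilon$. The construction is holomorphic in $s$.

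**The general case.** By a smooth partition of unity, split $v$ into $O(\lambda^\varepsilon)$ pieces $v_I$ supported on arcs $I$ of length $\lambda^{-\varepsilon}$.

For each $I$ choose $g$ in a fixed compact subset of $G$ so that $f-\log P(go,\cdot)$ has zero derivative at the centre of $I$. This is possible: in hyperboloid coordinates the angular derivative of $\log P(x,\cdot)$ at $1$ is $x_2/x_-$, which takes every real value on the horocycle $x_-=1$.

On $I$, the function $\tau(f-\log P(go,\cdot))$ has first derivative $O(\lambda^{1-\varepsilon})$ and higher derivatives $O(\lambda)$. Therefore $(v_IP(go,\cdot)^{-s})\circ g$ is slow. Let $F_I$ be its source from the first case. By (2.3), $F_I\circ g^{-1}$ is a source for $v_I$ with the same bounds. Summing over $I$, with $M$ doubled, proves the lemma. ∎

## 5. The main estimate

**Proposition 5.1.** *If $s\in\Omega_\varepsilon$ and $v_1,v_2$ are chirps, then $Z(s;v_1,v_2)\ll\lambda^{\nu+O(\varepsilon)}$.*

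*Proof.* For bounded $\tau$ this follows from Lemma 3.1. So let $|\tau|$ be large.

**Step 1: localisation to the limit set.** Put $h=\lambda^{\varepsilon-1}$. Choose a slow cutoff equal to $1$ on the $h$-neighbourhood of $\Lambda$ and supported in the $3h$-neighbourhood.

By (2.2), multiplying $v_1$ and $v_2$ by this cutoff changes only the terms of $Z$ with $e^{t(\gamma)}\ll\lambda$. By (2.1) the change is $O(\lambda^{\nu+\varepsilon})$. We may therefore assume $\|v_i\|_2^2\ll\lambda^{\delta-1+2\varepsilon}$. Lemma 4.1 then gives sources $F_1,F_2$ with
$$\|F_i^\Gamma\|_2\ll\lambda^{\delta/2+2\varepsilon}.\tag{5.1}$$

**Step 2: comparison with a matrix coefficient.** Keep the $F_i$ fixed, and let $z$ be a complex variable. Put
$$\mathcal K_z=\mathcal K[e^{-zr}\chi(r-\log\lambda)].$$
For $\operatorname{Re}z>1$, (2.4) gives
$$Z\big(z;\widehat F_1(z,\cdot),\widehat F_2(z,\cdot)\big)=(\mathcal K_zF_2^\Gamma,F_1^\Gamma)-H(z),\tag{5.2}$$
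where
$$H(z)=\sum_\gamma e^{-zt(\gamma)}\iint F_1(x)P_1^z\,F_2(y)P_2^z\,A_\gamma(x,y)\,dx\,dy$$
and
$$A_\gamma=e^{-z\Theta_\gamma}\chi(d(x,\gamma y)-\log\lambda)-1.$$
For fixed $\lambda$ and bounded $z$, Lemma 2.1(c) gives $A_\gamma=O(e^{-t(\gamma)})$. So $H$ is holomorphic on $\operatorname{Re}z>0$.

At $z=s$ we claim that
$$\|A_\gamma\|_{C^4(\mathbb B\times\mathbb B)}\ll\min(1,\lambda e^{-t(\gamma)}).$$
Let $C$ be a large constant. If $t(\gamma)\le\log\lambda-C$, then $A_\gamma=-1$. Otherwise $s\Theta_\gamma$ is $O(\lambda e^{-t(\gamma)})=O(1)$ in $C^4$. The factor involving $\chi$ is bounded in $C^4$, and it equals $1$ once $t(\gamma)\ge\log\lambda+C$. This proves the claim.

Apply Lemma 4.1(iii) in $x$ and then in $y$, and use (2.1). We get
$$H(s)\ll\lambda^{\nu+3\varepsilon}.\tag{5.3}$$

**Step 3: the operator norm.** Let $\widetilde\chi(w)=-w^{-1}\int\chi'(u)e^{wu}du$. Its only pole is at $0$, and it decays rapidly in vertical strips. For $\operatorname{Re}z>3/2$, Laplace inversion gives
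$$\mathcal K_z=\frac1{2\pi i}\int_{(3/2)}\widetilde\chi(\zeta-z)\,\lambda^{\zeta-z}\,\mathcal K[e^{-\zeta r}]\,d\zeta.$$

Let $\mathcal C$ be the contour that follows $\operatorname{Re}\zeta=\frac12+\frac\varepsilon2$ for $|\operatorname{Im}\zeta|\ge1$ and makes a rectangular detour through $\frac32\pm i$. It passes to the right of all the $s_j$. By (2.6),
$$\mathcal K_z=\frac1{2\pi i}\int_{\mathcal C}\widetilde\chi(\zeta-z)\lambda^{\zeta-z}\frac{R(\zeta)}{\mathfrak c(\zeta)}\,d\zeta+\frac1{2\pi i}\int_{(\varepsilon)}\widetilde\chi(\zeta-z)\lambda^{\zeta-z}\mathcal E(\zeta)\,d\zeta.\tag{5.4}$$
This continues $\mathcal K_z$ holomorphically to the region on the right of $\mathcal C$. By Lemma 3.1, (5.2) persists in that region, which contains $s$.

Using (2.7) and the rapid decay of $\widetilde\chi$, we find
$$\|\mathcal K_s\|\ll\lambda^{1/2+\varepsilon-\sigma}\lambda^{-1/2}+\lambda^{\varepsilon-\sigma}\ll\lambda^{\varepsilon-\sigma}.$$
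With (5.1) and (5.3), this bounds (5.2) at $z=s$ by $\lambda^{\nu+5\varepsilon}$.

Finally, $\|v_i\|_{C^2}\ll\lambda^2$. By Lemma 3.1 and Lemma 4.1(i), replacing $\widehat F_i(s,\cdot)$ by $v_i$ costs $O(\lambda^{3+2-10})$. ∎

## 6. High frequencies and sharp sectors

We now prove Theorem 2. Fix $s\in\Omega_\varepsilon$ and put $\lambda=2+|\tau|$. Let $E_i$ be the exceptional set of $v_i$. Define
$$e^{r_i}=1+N_i\lambda^{\varepsilon-1},\qquad\mathcal R_i(b)=\max\big(r_i,-\log\operatorname{dist}(b,E_i)\big)\in[0,\infty],$$
with $\mathcal R_i=r_i$ if $E_i$ is empty.

### 6.1. Cusp excursions

Since $\Gamma$ is geometrically finite, a bounded neighbourhood of the convex core is compact outside the cusps. So there are $D>0$ and a $\Gamma$-invariant family of disjoint open horodiscs, based at parabolic points, with the following property. Every point of a segment $[o,\gamma o]$ at distance more than $D$ from $\Gamma o$ lies in one of the horodiscs. The family is empty if there are no cusps.

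We parametrise segments and rays from $o$ by arc length. Call a time *thick* if the corresponding point is at distance at most $D$ from $\Gamma o$.

**Lemma 6.1.** *Fix $L$. Let $\mathcal B$ be the set of $\gamma\in\Gamma$ for which the thick times of $[o,\gamma o]$ in*
$$\big[\mathcal R_1(b(\gamma)),\ t(\gamma)-\mathcal R_2(b(\gamma^{-1}))\big]$$
*can be covered by $L$ unit intervals. For any $r_1,r_2\ge0$ and $\frac12+\varepsilon\le\sigma\le2$,*
$$\sum_{\gamma\in\mathcal B}e^{-\sigma t(\gamma)}\ll_Le^{(\nu+\varepsilon)(r_1+r_2)}.$$

*Proof.* Let $\mathcal S_i$ consist of the $g\in\Gamma$ with $t(g)\le r_i+D$, together with those for which $go$ is within a suitably large fixed distance of a ray $[o,\xi)$ with $\xi\in E_i$. Each ray contributes $O(1)$ elements per unit length. So by (2.1),
$$\sum_{g\in\mathcal S_i}e^{-\sigma t(g)}\ll e^{(\nu+\varepsilon)r_i}.$$

Only finitely many of the horodiscs are within distance $D$ of $o$. Let $\mathcal P$ consist of the elements of $\Gamma$ that send one of these to one of these, together with those with $t\le2D+1$. Then $\mathcal P$ is the union of a finite set and finitely many cosets of cyclic parabolic groups $\langle p\rangle$. Since $t(p^m)=2\log(1+|m|)+O(1)$ and $\sigma\ge\frac12+\varepsilon$,
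$$\sum_{g\in\mathcal P}e^{-\sigma t(g)}\ll1.$$

Let $\gamma\in\mathcal B$ and $t=t(\gamma)$, and abbreviate the interval in the statement to $[\mathcal R_1,t-\mathcal R_2]$. The times $0$ and $t$ are thick. Let $u_0$ be the last thick time in $[0,\min(\mathcal R_1,t)]$. Let $u_*$ be the first thick time in $[\max(u_0,t-\mathcal R_2),t]$. All thick times strictly between them lie in $[\mathcal R_1,t-\mathcal R_2]$.

List the first and last thick times in each $[j,j+1]\cap[u_0,u_*]$, $j\in\mathbb Z$, that contains one. This gives $u_0<\dots<u_m=u_*$ with $m=O_L(1)$. Consecutive times either differ by at most $1$ or have no thick time between them. In the second case the open segment between them lies in a single horodisc.

Choose $g_j\in\Gamma$ with $g_jo$ within $D$ of the point at time $u_j$. In both cases $p_j=g_{j-1}^{-1}g_j$ lies in $\mathcal P$. Also $g_0\in\mathcal S_1$, because $u_0\le\mathcal R_1$. Likewise $g'=\gamma^{-1}g_m\in\mathcal S_2$, because $t-u_*\le\mathcal R_2$. Thus
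$$\gamma=g_0\,p_1\cdots p_m\,g'^{-1},\qquad t(\gamma)\ge t(g_0)+\sum_jt(p_j)+t(g')-O_L(1).$$
Summing over all such factorisations proves the lemma. ∎

### 6.2. A stopping-time partition of unity

Choose $K\ge1$ so that $|b-b(a)|\le\frac K2e^{-t(a)}$ whenever $ao$ is within $D$ of the ray $[o,b)$. For $a\in\Gamma$ let
$$\psi_a(b)=\chi\big(2-e^{t(a)}|b-b(a)|/K\big).$$
This function equals $1$ for $|b-b(a)|\le Ke^{-t(a)}$ and vanishes for $|b-b(a)|\ge2Ke^{-t(a)}$.

Call $a$ *admissible* if $t(a)\ge\mathcal R_1(b(a))+\log4K$. In that case $\operatorname{supp}\psi_a$ misses $E_1$. Enumerate the admissible elements by nondecreasing $t(a)$, write $\prec$ for this order, and set
$$\rho_a=\psi_a\prod_{a'\prec a}(1-\psi_{a'}),\qquad\rho_\infty=\prod_a(1-\psi_a),\qquad t(\infty)=\infty.$$
These functions are nonnegative and sum to $1$.

Any $b$ lies in the support of $O(1)$ of the $\psi_{a'}$ with $t(a')$ in a given unit interval, since the points $a'o$ then lie in a ball of bounded radius. The Leibniz rule therefore gives
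$$\rho_a^{(j)}\ll_je^{jt(a)}\qquad(a\ne\infty).\tag{6.1}$$

Put $C=D+\log5K$. Suppose the ray $[o,b)$ has a thick time $u\ge\mathcal R_1(b)+C$, and let $a'o$ be an orbit point within $D$ of the corresponding point. Then
$$t(a')\ge\mathcal R_1(b)+\log5K,\qquad|b-b(a')|\le\tfrac K2e^{-t(a')}.$$
It follows that $\operatorname{dist}(b(a'),E_1)\ge4Ke^{-t(a')}$, so $a'$ is admissible. Moreover $\psi_{a'}=1$ within $\frac K2e^{-t(a')}$ of $b$. If also $u\le t(a)-C$, then $t(a')\le t(a)-\log5$, so $a'\prec a$.

This has two consequences.

* **(A)** If $\rho_a(b)\ne0$, with $a=\infty$ allowed, then $[o,b)$ has no thick time in $[\mathcal R_1(b)+C,\,t(a)-C]$.
* **(B)** If $a\ne\infty$ and $\rho_a\not\equiv0$, then $[o,ao]$ has no thick time in $[\mathcal R_1(b(a))+C,\,t(a)-C]$. Otherwise, taking $b=b(a)$ above, we would have $\psi_{a'}=1$ on all of $\operatorname{supp}\psi_a$.

Discard the $a$ with $\rho_a\equiv0$. By (B) and Lemma 6.1, applied with $r_2=0$ and $E_2=\emptyset$,
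$$\sum_{a\ne\infty}e^{-\sigma t(a)}\ll e^{(\nu+\varepsilon)r_1}.\tag{6.2}$$
Construct a second partition $\rho'_c$ in the same way from $\mathcal R_2$.

### 6.3. Proof of Theorem 2

Insert $1=\sum_{a,c}\rho_a(b(\gamma))\rho'_c(b(\gamma^{-1}))$ into the series $Z$. We estimate the resulting pieces and justify the analytic continuation at the end.

**Short terms.** These are the terms with $t(\gamma)\le t(a)+t(c)$. They include all terms with $a=\infty$ or $c=\infty$.

For a nonzero short term, apply (A) to $\gamma$ and to $\gamma^{-1}$. It shows that each thick time of $[o,\gamma o]$ in $[\mathcal R_1,t(\gamma)-\mathcal R_2]$ is within $C$ of an endpoint or of $t(a)$. So $\gamma\in\mathcal B$ for a fixed $L$. Since the partitions sum to $1$, Lemma 6.1 bounds the sum of the absolute values of all short terms by
$$O\big(e^{(\nu+\varepsilon)(r_1+r_2)}\big).\tag{6.3}$$

**Rescaling.** Fix $a,c\ne\infty$. Put $x=a^{-1}o$, $y=c^{-1}o$ and $\ell=t(a)+t(c)$, and define
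$$U_a=(\rho_av_1)\circ a,\qquad w_a=U_a\cdot\big(e^{t(a)}P(x,\cdot)\big)^s.$$
Define $U'_c$ and $w'_c$ similarly from $\rho'_c$, $v_2$ and $y$.

On $\operatorname{supp}\psi_a$ we have $P(ao,\cdot)\asymp e^{t(a)}$. By (2.3), on $\operatorname{supp}U_a$ we therefore have $P(x,b)\asymp e^{-t(a)}$, that is, $|b-x|\gg1$. In such a region, all derivatives of the boundary map $a$ are $O(e^{-t(a)})$. The function $\log(e^{t(a)}P(x,\cdot))$ is bounded there with all its derivatives, and we may modify it away from $\operatorname{supp}U_a$ so that this holds everywhere.

By (6.1) and $t(a)\ge r_1$,
$$U_a^{(j)}\ll_j(1+N_1e^{-t(a)})^j\ll\lambda^{(1-\varepsilon)j}.$$
So $w_a$ and $w'_c$ are chirps, uniformly in $a$ and $c$.

**Long terms.** Write $\gamma=agc^{-1}$ with $g\in\Gamma$. We compare
$$I_g=U_a(a^{-1}b(\gamma))\,U'_c(c^{-1}b(\gamma^{-1}))\,e^{-st(\gamma)}\,\mathbf 1_{t(\gamma)>\ell},$$
which is the remaining term indexed by $(\gamma,a,c)$, with
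$$I'_g=e^{-s\ell}\,w_a(b(g))\,w'_c(b(g^{-1}))\,e^{-st(g)}.$$
We claim that
$$|I_g-I'_g|\ll e^{-\sigma(\ell+t(g))}\min(1,\lambda e^{-t(g)}).\tag{6.4}$$

For bounded $t(g)$, both terms are $O(e^{-\sigma\ell})$ and the claim holds. So let $t(g)$ be large, and suppose one of the terms is nonzero. We first show that
$$t(\gamma)=d(x,gy)=\ell+t(g)+O(1).\tag{6.5}$$

If $I'_g\ne0$, then $P_1P_2\asymp e^{-\ell}$, and (6.5) follows from Lemma 2.1(a). If $I_g\ne0$, then $[o,\gamma o]$ passes within $O(1)$ of $ao$ at time $t(a)$. It also passes within $O(1)$ of $\gamma co=ago$ at the later time $t(\gamma)-t(c)$. This again gives (6.5).

By (6.5) and Lemma 2.1(a), we have $P_1P_2\asymp e^{-\ell}$ and $\Theta_g(x,y)\ll e^{-t(g)}$.

Next, $a^{-1}b(\gamma)$ is the endpoint of the ray from $x$ through $gy$. By (6.5) this ray passes within $O(1)$ of $o$ and then of $go$. So the ray from $o$ with the same endpoint also passes within $O(1)$ of $go$. Hence
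$$a^{-1}b(\gamma)=b(g)+O(e^{-t(g)}),$$
and symmetrically $c^{-1}b(\gamma^{-1})=b(g^{-1})+O(e^{-t(g)})$.

The functions $U_a$ and $U'_c$ are bounded and $O(\lambda)$-Lipschitz, and $e^{-st(\gamma)}=e^{-st(g)}(P_1P_2)^se^{-s\Theta}$. This proves (6.4).

**Conclusion.** We have the decomposition
$$Z(s;v_1,v_2)=\text{(short terms)}+\sum_{a,c\ne\infty}\Big(e^{-s(t(a)+t(c))}Z(s;w_a,w'_c)+\sum_g(I_g-I'_g)\Big).\tag{6.6}$$

To justify it, keep the partitions fixed and replace $s$ by a variable $z$. For $\operatorname{Re}z>1$ it is a rearrangement of an absolutely convergent series. The functions $w_a,w'_c$ are holomorphic in $z$ and locally bounded in $C^2$, uniformly in $a$ and $c$. Also (6.4) holds with $\lambda+|z|$ in place of $\lambda$.

By Lemma 3.1, (2.1), (6.2) and (6.3), the right side of (6.6) therefore converges locally uniformly for $\operatorname{Re}z>1/2$ away from the $s_j$. At the $s_j$ it has at most simple poles. This proves the continuation, and proves (6.6) at $z=s$.

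Now Proposition 5.1, together with (2.1) and (6.2)–(6.4), gives
$$Z(s;v_1,v_2)\ll\big(\lambda e^{r_1+r_2}\big)^{\nu+O(\varepsilon)}.$$
Since $\lambda e^{r_1+r_2}\ll\lambda^{2\varepsilon}(\lambda+Q)$ and $\varepsilon$ is arbitrary, Theorem 2 follows. ∎

## 7. Counting

### Proof of Theorem 1

Define $X>1$ by $X+X^{-1}=T^2$, so that $\|\gamma\|<T$ means $t(\gamma)<\log X$. Let $S(X)$ be the sum in the theorem, and put
$$c_j=s_j^{-1}\operatorname{Res}_{s=s_j}Z(s;v_1,v_2).$$
Theorem 2 and Cauchy's formula on a small circle give $c_j\ll Q^{\delta-s_j+\varepsilon}$.

If $Q>X$, then $S(X)$ and all the main terms are $\ll X^{1/2+\varepsilon}Q^\alpha$, and the estimate is trivial. So assume $Q\le X$. Then $c_jX^{s_j}\ll X^{\delta+\varepsilon}$.

Fix a smooth probability density $\omega$ supported in $(-1,1)$, and put $\widetilde\omega(s)=\int\omega(u)e^{su}du$. For $X^{-1}\le\eta\le1$, Laplace inversion gives
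$$S_\eta(X):=\int\omega(u)S(Xe^{\eta u})\,du=\frac1{2\pi i}\int_{(2)}Z(s;v_1,v_2)\,\widetilde\omega(\eta s)\,X^s\,\frac{ds}s.\tag{7.1}$$

Move the contour to $\sigma=\frac12+\varepsilon$. On this line $Z\ll(|s|+Q)^\alpha$ by Theorem 2, and $\widetilde\omega(\eta s)\ll(1+\eta|s|)^{-2}$. Since $\widetilde\omega(\eta s_j)=1+O(\eta)$, we get
$$S_\eta(X)=\sum_jc_jX^{s_j}+O\Big(X^{2\varepsilon}\big(\eta X^\delta+X^{1/2}\eta^{-\alpha}+X^{1/2}Q^\alpha\big)\Big).\tag{7.2}$$

Let $S^{\mathbf 1}_\eta$ denote $S_\eta$ for $v_1=v_2=1$. By positivity,
$$|S(X)-S_\eta(X)|\ll\#\{\gamma:|t(\gamma)-\log X|\le\eta\}\le S^{\mathbf 1}_\eta(Xe^{2\eta})-S^{\mathbf 1}_\eta(Xe^{-2\eta}).$$
Applying (7.2) to the right side shows that (7.2) also holds for $S(X)$.

Choose $\eta=X^{-\alpha/(1+\alpha)}$. Then
$$\eta X^\delta=X^{1/2}\eta^{-\alpha}=X^{\frac12+\frac{\alpha^2}{1+\alpha}}\asymp T^{1+\frac{(2\delta-1)^2}{2\delta+1}}.$$
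Replacing $X^{s_j}$ by $T^{2s_j}=X^{s_j}(1+O(X^{-2}))$ is harmless. This proves the estimate.

For smooth weights, the formula for $c_0$ comes from Lemma 3.1. Hence the measures
$$T^{-2\delta}\sum_{\|\gamma\|<T}\mathrm{Dirac}_{(b(\gamma),\,b(\gamma^{-1}))}$$
converge weakly to the stated multiple of $\mu\times\mu$. Since $\mu$ has no atoms, the formula extends to weights with finitely many discontinuities. ∎

### Proof of Theorem 3

Only the estimate of the integral in (7.1) on the line $\sigma=\frac12+\varepsilon$ changes. A bounded range of $\tau$ contributes $O(X^{1/2+\varepsilon})$. Split the rest into dyadic blocks $\lambda\le|\tau|\le2\lambda$ with $\lambda$ large.

On each block, run the proof of Proposition 5.1 with this fixed $\lambda$. It gives $Z(s;v_1,v_2)=Z^\flat(s)+O(1)$, where
$$Z^\flat(s)=Z_0(s)+(\mathcal K_sF_{2,s}^\Gamma,F_{1,s}^\Gamma)-H(s).$$
Here $Z_0$ is the finite sum from Step 1, the $F_{i,s}$ are the sources at the parameter $s$, and $H(s)$ is formed with these sources.

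The localised weights are slow and independent of $s$. So by Lemma 4.1, the sources are holomorphic and satisfy (5.1) on the rectangles
$$\tfrac12-\beta+\varepsilon\le\sigma\le\tfrac12+\varepsilon,\qquad\lambda\le|\tau|\le2\lambda.$$
On these rectangles $Z_0$ and $H$ are holomorphic. By the arguments of Steps 1 and 2, they are $\ll\lambda^{\alpha+\beta+O(\varepsilon)}$.

Choose $\phi\in C_c^\infty(\Gamma\backslash\mathbb D)$ equal to $1$ on the image of $\mathbb B$. Multiply (5.4) by $\phi$ on both sides, and push the parts of $\mathcal C$ with $|\operatorname{Im}\zeta|\ge C_0+1$ to $\operatorname{Re}\zeta=\frac12-\beta$. By (1.2), $\phi\mathcal K_s\phi$ is holomorphic on the rectangles, with norm $\ll\lambda^{-1/2+2\beta+O(\varepsilon)}$. Therefore
$$Z^\flat(s)\ll\lambda^{\alpha+2\beta+O(\varepsilon)}.$$

Shift each block of the integral of $Z^\flat$ to the left edge of its rectangle. Since $\alpha+2\beta<1$, the horizontal sides contribute $\ll X^{1/2+\varepsilon}(1+\eta\lambda)^{-2}$. So does the difference $Z-Z^\flat$. The left edge contributes
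$$\ll X^{1/2-\beta+\varepsilon}\lambda^{\alpha+2\beta+O(\varepsilon)}(1+\eta\lambda)^{-2}.$$

Summing over the blocks, we can replace the error in (7.2) by
$$X^{O(\varepsilon)}\big(\eta X^\delta+X^{1/2}+X^{1/2-\beta}\eta^{-\alpha-2\beta}\big).$$
Remove the smoothing as before, and take $\eta=X^{-(\alpha+\beta)/(1+\alpha+2\beta)}$. ∎
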